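\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\newtheorem{theoremA}{Theorem}

\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}

\begin{document}

\title[Frozen variables and irrationality]
{Frozen variables and irrationality of complete intersections in Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A hyperplane section of the Grassmannian $\Gr_{k,n}$ is rational. We prove that a very general hypersurface of any other degree, quadrics included, is not stably rational, provided that $2\le k\le n/2$ and $k(n-k-1)\le 2^{k-1}-2$. For a given $n$ this covers all but $O(\log n)$ values of $k$. The same holds for every very general complete intersection which is not a linear section. For arbitrary $k$ and $n$ we give an irrationality criterion in terms of $k$, the largest degree and the Fano index. The proof degenerates the Grassmannian and specializes frozen variables of its cluster algebra.
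\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety. If $X$ is rational, stably rational or retract rational, then it admits a decomposition of the diagonal. The specialization method of Voisin \cite{Voi15}, Colliot-Th\'el\`ene and Pirutka \cite{CTP16} and Schreieder \cite{Sch19} rules out such a decomposition by looking at one well chosen degeneration of $X$. This paper deals with the rationality problem for hypersurfaces and complete intersections in Grassmannians.

Let $2\le k\le n/2$, and let $X\subset\Gr_{k,n}$ be a very general complete intersection of positive dimension, of degrees $d_1\ge\dots\ge d_m$ in the Pl\"ucker embedding. We write
\[
d=d_1,\qquad \iota=n-(d_1+\dots+d_m),\qquad \kappa=\min(\iota,\ n-k-d+1).
\]
The canonical bundle of $X$ is $\mathcal O(-\iota)$. Thus the problem concerns the Fano range $\iota\ge1$, where $\iota$ is the index.

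In projective space, Schreieder \cite{Sch19} proved that a very general hypersurface of dimension $N\ge3$ and degree at least $\log_2N+2$ is not stably rational. The bound was improved by Moe \cite{Moe} and by Lange and Schreieder \cite{LS}. Hypersurfaces in $\Gr_{2,n}$ were studied by Yoshino \cite{Yos}, using the tropical method of Nicaise and Ottem \cite{NO22}. Lange and Zhang \cite{LZ} treated hypersurfaces in all Grassmannians. These results require the degree to be at least four, and to grow like the logarithm of the dimension. We show that for most Grassmannians degree two is enough.

\begin{theoremA}\label{thm:A}
Assume that $k(n-k-1)\le 2^{k-1}-2$. If $d\ge2$, then $X$ has no decomposition of the diagonal, and hence is neither stably nor retract rational. In particular, a very general hypersurface in $\Gr_{k,n}$ is stably rational if and only if it is a hyperplane section.
\end{theoremA}

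The assumption holds for all $\Gr_{k,2k}$ with $k\ge6$, and whenever $k\ge 2\log_2n$. Theorem \ref{thm:A} is a consequence of the following criterion.

\begin{theoremA}\label{thm:B}
Let $\iota\ge1$. Then $X$ has no decomposition of the diagonal in each of the following cases:
\begin{enumerate}
\item $d=2$, $k\ge6$ and $k\kappa\le 2^{k-1}-2$;
\item $d\ge3$ and $k(\kappa+1)<2^{k(d-2)}$.
\end{enumerate}
\end{theoremA}

So the logarithmic lower bound on the degree gets divided by $k$. Moreover, since $\kappa\le\iota$, a bound on the index gives irrationality for all $n$ at once.

The independence of $n$ comes from an idea of Feigin and Li \cite{FL}. They regard the frozen variables of the Grassmannian cluster algebra as free parameters, assign values to them, and control the resulting fibers through the Gelfand--Tsetlin degeneration. We use the equations of degrees $d_2,\dots,d_m$ to assign the value one to products of frozen variables. A frozen variable uses up one unit of the index, but it degenerates to the product of a whole diagonal of matrix entries. The degenerate fiber is a torus, whose coordinates and their inverses are all limits of Pl\"ucker monomials. This allows us to pass from the rest of the matrix to the whole of it by the double cone construction of \cite{Moe,LS}. Bounds in terms of the index for complete intersections in projective space were obtained in a related way in \cite{LZ}.

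On the rest of the matrix we place a quadric bundle of the kind introduced in \cite{Sch19}. A minor has degree one in each of its rows, so a form of degree $d$ may have degree $d$ in each of the $k$ rows simultaneously. The base of the bundle can therefore have dimension about $k$ times larger than in projective space. The plan is as follows.
\[
X\ \xrightarrow{\ \text{degeneration, frozen variables}\ }\ X_0\
\xrightarrow{\ \text{double cones}\ }\ \text{quadric bundle}.
\]
The arrows stand for reductions, not for morphisms. The method says nothing about linear sections, and it does not decide the cases in which $kd$ is small compared with $\log_2\iota$.

Section \ref{sec:prelim} contains the background. In Section \ref{sec:alg} we write down the equations of the special fiber $X_0$. In Section \ref{sec:special} we show that the diagonal class of $X_0$ does not vanish. In Section \ref{sec:generic} we pass to the generic fiber and prove the two theorems.

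\section{Preliminaries}\label{sec:prelim}

We set $c=n-k$, so that $c\ge k\ge2$, and $[s]=\{1,\dots,s\}$. All fields have characteristic zero.

\subsection{Grassmannians and frozen variables}\label{subsec:frozen}
The row spaces of the matrices $(\mathrm{Id}\,|\,Z)$, where $Z=(z_{ij})$ has size $k\times c$, form an affine chart $\bA^{kc}\subset\Gr_{k,n}$. Up to sign, the Pl\"ucker coordinates restrict to the minors of $Z$ of all sizes, the empty minor being $1$. Hence the forms of degree $e$ restrict to the linear combinations of products of at most $e$ minors.

The frozen variables of the cluster structure of \cite{Sc06} are the $n$ Pl\"ucker coordinates with cyclically consecutive indices. One of them equals $1$ on the chart. The other $n-1$ are the square solid minors built on the $k+c-1$ diagonals $\{z_{ij}: j-i=\mathrm{const}\}$ of $Z$. In the Gelfand--Tsetlin degeneration each of these is replaced by the product of the entries of its diagonal.

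\subsection{Zero-cycles}
Let $V$ be a smooth geometrically integral variety over a field $\Bbbk$, not necessarily proper. The generic point of $V$ defines a class
\[
\delta_V\in\CH_0(V_{\Bbbk(V)})/2 .
\]
The use of this class for open varieties follows \cite{Sch19,LS}. A projective complex variety $X$ has a decomposition of the diagonal if its generic point is rationally equivalent, on $X_{\bC(X)}$, to a point of $X(\bC)$.

\begin{lem}\label{lem:delta}
\begin{enumerate}
\item If $\delta_V=0$, then $\CH_0(V_M)/2=0$ for every field $M\supset\Bbbk$.
\item The vanishing of $\delta_V$ is unaffected by an extension of algebraically closed ground fields.
\item Let $\mathcal V$ be smooth over $\bC[[\pi]]$, with both fibers geometrically integral. If $\delta$ vanishes for the geometric generic fiber, then it vanishes for the special fiber.
\item If a smooth projective complex variety $X$ has a decomposition of the diagonal, then $\delta_U=0$ for every nonempty open subset $U\ne X$.
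\end{enumerate}
\end{lem}

\begin{proof}
We use the specialization homomorphism over a discrete valuation ring \cite[\S20.3]{Ful}. It needs no properness, and it takes the generic point of a section to the special point.

(1) A point of $V(M)$ is obtained from the generic point of $V_M$ by successive specializations along a regular system of parameters. Any closed point is the push-forward of a point which is rational over its residue field.

(2) A relation over the larger field is defined over $\Bbbk(S)$ for some smooth variety $S$. Specialize it at a point of $S(\Bbbk)$.

(3) After replacing $\pi$ by a root, the class vanishes for the generic fiber. Specialize over the local ring of $\mathcal V$ at the generic point of the special fiber.

(4) All points of $X(\bC)$ are rationally equivalent in this case, so the point in the decomposition may be taken outside $U$.
\end{proof}

\subsection{Symbols}\label{subsec:symbols}
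For a field $K\supset\bC$ we write $H^s(K)=H^s(K,\bZ/2)$. The symbol $(a_1,\dots,a_s)\in H^s(K)$ of elements of $K^\times$ is multilinear and alternating. We need the following standard facts.
\begin{itemize}
\item[(S1)] $H^s(K)=0$ if the transcendence degree of $K$ over $\bC$ is less than $s$.
\item[(S2)] Put $a_A=\prod_{i\in A}a_i$. If the Pfister form $\sum_{A\subset[s]}a_Ay_A^2$ is isotropic over $K$, then $(a_1,\dots,a_s)=0$ \cite{EL72}.
\item[(S3)] The group $H^s(K)$ injects into that of any purely transcendental extension. For a henselian valued field of residue characteristic zero, the cohomology of the residue field injects into that of the field, compatibly with symbols of units.
\item[(S4)] On a smooth variety, a class without residues along divisors has a value at every point, and restricts to such a class on every smooth subvariety. If it vanishes at the generic point, then all its values vanish \cite{CT95}. On a smooth proper variety over $K$, the sum of the corestrictions of these values defines a homomorphism $\CH_0\to H^s(K)$ \cite{Mer08}.
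\end{itemize}

\section{Algebras: degeneration and specialization}\label{sec:alg}

In this section and the next one we assume the hypotheses of Theorem \ref{thm:B}. The goal here is a system of $m$ polynomials on $\bA^{kc}$ which is a limit of systems of degrees $d_1,\dots,d_m$.

\subsection{The degeneration}
Put
\[
s=\begin{cases}k-1,& d=2,\\ \min(c,\,k(d-2)),& d\ge3.\end{cases}
\]
Note that $2\le s\le c$, and that $s\ge k$ when $d\ge3$. For $j\in[s]$, let $x_j$ be the entry $z_{ij}$ with $i\equiv j\pmod k$. We call these entries \emph{marked}. Every row contains at most $\max(1,d-2)$ of them. We write $x_A=\prod_{j\in A}x_j$ for $A\subset[s]$. Let $Z'$ be the matrix formed by the last $c-s$ columns of $Z$.

Give an unmarked entry $z_{ij}$ the weight $ij$, and give each marked entry the weight $k^2c+1$. A monomial is called \emph{basic} if it is, up to sign, the only term of largest weight in some minor of $Z$. It is called \emph{$e$-admissible} if it is a product of at most $e$ basic monomials.

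\begin{lem}\label{lem:basic}
The following monomials are basic:
\begin{enumerate}
\item any entry of $Z$;
\item any product of marked entries from distinct rows;
\item any product of distinct entries from one diagonal of $Z'$;
\item for $d=2$, the monomial $x_Az_{ij}$, where $z_{ij}$ is unmarked and $i,j\notin A$.
\end{enumerate}
\end{lem}

\begin{proof}
Take the minor on the rows and columns which occur in the monomial. Case (1) is clear. In cases (2) and (4), exactly one term of the minor contains all marked entries of the submatrix, and one marked entry outweighs any $k$ unmarked ones. Case (3) is the rearrangement inequality.
\end{proof}

\subsection{Specializing the frozen variables}
If $s<c$, then $Z'$ is a chart of $\Gr_{k,n-s}$ and has $n-s-1$ diagonals. By Section \ref{subsec:frozen} and Lemma \ref{lem:basic}, the products along these diagonals are the limits of the nonconstant frozen variables of that Grassmannian. We distribute them among the last $m-1$ equations.

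\begin{lem}\label{lem:blocks}
There are disjoint nonempty sets $Q_2,\dots,Q_m$ of unmarked entries with the following properties. Each $Q_j$ is a single entry or a union of at most $d_j$ diagonals of $Z'$. Call an unmarked entry \emph{free} if it lies in no $Q_j$, and let $r$ be the number of free entries. Then $r\ge2$, and:
\begin{enumerate}
\item if $d\ge3$, then $r<2^s$;
\item if $d=2$, then $z_{kk}$ is free, and every row of $Z'$ has at most $\ell=\max(\kappa+2-k,1)$ free entries.
\end{enumerate}
\end{lem}

\begin{proof}
Declare all diagonals of $Z'$ available, except for the corner diagonal $\{z_{kk}\}$ when $d=2$. Let $N$ be the number of available diagonals, and put
\[
b=d_2+\dots+d_m=n-d-\iota .
\]
If $m-1\le N$, distribute $\min(b,N)$ available diagonals so that $Q_j$ receives between $1$ and $d_j$ of them. If $m-1>N$, give one available diagonal to each of $N$ sets, and one unmarked entry of the first $s$ columns to each remaining set.

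We check that at least two of the $s(k-1)\ge 2$ unmarked entries of the first $s$ columns stay free. We have $m-1\le b\le n-d-1$. There are three cases.
\begin{itemize}
\item If $d=2$, then $N=n-k-1$ and $m-1-N\le k-2\le (k-1)^2-2$.
\item If $d\ge3$ and $s<c$, then $N=n-s-1$ and $m-1-N\le s-3$.
\item If $s=c$, then $d\ge 3$, $N=0$ and $m-1\le k+c-4\le c(k-1)-2$.
\end{itemize}

Let $d\ge3$. If $Z'$ has no free entries, then $r\le s(k-1)\le s(s-1)<2^s$. Otherwise $s=k(d-2)$, and the number of unused diagonals is $N-b=\iota+d-1-s$. A row of $Z'$ then has at most
\[
\min(\iota+d-1-s,\ c-s)=\kappa+d-1-s
\]
free entries. Hence $r\le s(k-1)+k(\kappa+d-1-s)=k(\kappa+1)<2^s$.

Let $d=2$. The number of unused diagonals is $\max(\iota+2-k,1)$, and $Z'$ has $c-k+1\ge1$ columns. The smaller of these two numbers is $\ell$.
\end{proof}

We denote the free entries by $y_1,\dots,y_r$, with $y_1=z_{kk}$ if $d=2$.

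\begin{lem}\label{lem:sets}
There are distinct nonempty subsets $A_1,\dots,A_r$ of $[s]$, with $A_1=[s]$, such that all monomials $x_{A_p}y_p^2$ are $d$-admissible.
\end{lem}

\begin{proof}
For $d\ge3$ every $x_A$ is $(d-2)$-admissible, and it is enough that $r<2^s$.

Let $d=2$. Define the type of a free entry $z_{ij}$ as $\{i,j\}\cap[s]$. By Lemma \ref{lem:basic}, it suffices to choose each $A_p$ disjoint from the type of $y_p$. A given type of size $2$, $1$ or $0$ occurs at most $2$, $\ell+1$ or $\ell$ times, respectively. Add dummy entries so that these bounds are attained. The total number of entries becomes
\begin{equation}\label{eq:total}
s(s-1)+s(\ell+1)+\ell=k\max(\kappa,k-1)+1\le 2^s-1 .
\end{equation}
The inequality follows from the hypothesis, since $k(k-1)\le2^{k-1}-2$ for $k\ge6$.

We apply Hall's marriage theorem. The deficiency of a set of entries is its size minus the number of nonempty subsets of $[s]$ allowed for at least one of its members. This function is supermodular, so there is a largest set on which it is maximal. That set is invariant under the symmetries of the problem, and with any entry it contains all entries of larger type. Therefore it is enough to check Hall's condition for the entries with types of size at least $2$, at least $1$ and at least $0$. The third condition is \eqref{eq:total}. The first two read
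\[
s(s-1)\le 2^s-s-2,\qquad s(s-1)+s(\ell+1)\le2^s-2,
\]
and they follow from \eqref{eq:total} because $\ell\ge1$.

The set $[s]$ can only be matched with an entry of empty type, and $y_1$ has empty type. So we may exchange or replace $A_1$ to get $A_1=[s]$.
\end{proof}

\subsection{The equations}
Let $e=\lfloor d/2\rfloor$ and
\[
G=\prod_{i=1}^k\Bigl(1+\sum_{x_j\text{ in row }i}x_j^{\,e}\Bigr).
\]
The Newton polytope of $G^2$ is a product of standard simplices dilated by $2e$. Each row has fewer than $2e$ marked entries, so
\begin{equation}\label{eq:interior}
(1,\dots,1)\text{ is an interior point of the Newton polytope of }G^2 .
\end{equation}

List the elements of $Q_j$ as $q_{j,1},\dots,q_{j,N_j}$. Choose complex numbers $t$ and $\tau_{j,i}$ which are algebraically independent over $\bQ$, and define
\begin{align*}
g&=tG^2+x_{[s]},\qquad\qquad F=g+\sum_{p=1}^r x_{A_p}y_p^2,\\
F_1&=F+\sum_{j=2}^m\sum_{i=1}^{N_j-1}\bigl(q_{j,1}\cdots q_{j,i}+\tau_{j,i}\,q_{j,i+1}\cdots q_{j,N_j}\bigr),\\
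F_j&=q_{j,1}\cdots q_{j,N_j}-1,\qquad 2\le j\le m.
\end{align*}

\begin{cor}\label{cor:admissible}
For $1\le j\le m$, every monomial of $F_j$ is $d_j$-admissible.
\end{cor}

\begin{proof}
The monomials of $g$ have degree at most $d$ in the marked entries of each row, so they are $d$-admissible. Any product of distinct elements of $Q_j$ is $d_j$-admissible, and $d_j\le d$. The remaining monomials are covered by Lemma \ref{lem:sets}.
\end{proof}

\begin{example}
Take a cubic and five hyperplanes in $\Gr_{3,9}$, so that $\iota=\kappa=1$ and $s=3$. The marked entries are $z_{11},z_{22},z_{33}$, and the six other entries of the first three columns are free. The hyperplanes degenerate to
\[
z_{34}=1,\quad z_{24}z_{35}=1,\quad z_{14}z_{25}z_{36}=1,\quad z_{15}z_{26}=1,\quad z_{16}=1 .
\]
These equations cut out a four-dimensional torus in the space of matrices $Z'$.
\end{example}

\section{Varieties: the special fiber}\label{sec:special}

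We study the affine scheme
\[
X_0=\{F_1=\dots=F_m=0,\ \ g\,x_{[s]}\ne0\}\subset\bA^{kc}.
\]
We first treat the equation $F=0$, and then add the coordinates of the torus one at a time.

\subsection{The quadric bundle}
Let $B_0\subset\bA^{s+r}$ be the open set $g\,x_{[s]}\ne0$, and let $Y=\{F=0\}\subset B_0$. At every point of $Y$ some $y_p$ is nonzero, so $dF\ne0$ there. Since $r\ge2$, the variety $Y$ is smooth and integral. The proof below adapts the argument of \cite{Sch19} to our polynomial $g$.

\begin{prop}\label{prop:quadric}
One has $\delta_Y\ne0$.
\end{prop}

\begin{proof}
Let $K=\bC(Y)$ and $\alpha=(x_1,\dots,x_s)\in H^s(K)$. The field $K$ is the function field of the quadric $q=\langle g,x_{A_1},\dots,x_{A_r}\rangle$ over $\bC(x)$.

\emph{Step 1: $\alpha\ne0$.} Choose a valuation of $\bC$ which is trivial on $\bQ$ and positive on $t$, with residue field $\Bbbk$. Let $E$ be the henselization of $\bC(x)$ for its Gauss extension. The residue field of $E$ is $\Bbbk(x)$, where the symbol $(x_1,\dots,x_s)$ is nonzero, as one sees by taking successive residues. By (S3) it is nonzero over $E$. The element $g/x_{[s]}$ has residue $1$, so it is a square in $E$. Since $A_1=[s]$, the form $q$ is isotropic over $E$. Thus $E(q)$ is purely transcendental over $E$, and the symbol is nonzero over $E(q)\supset K$.

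\emph{Step 2: if $\nu$ is a divisorial valuation of $K/\bC$ with no center on $Y$, then $\alpha$ vanishes over the completion $K_\nu$.}

Suppose that $\nu(x_i)\ne0$ for some $i$. Choose a basis $u_1,\dots,u_{s-1},w$ of the group of Laurent monomials in $x$ with all $\nu(u_i)=0$. Then $\alpha=(u_1,\dots,u_{s-1},w)$. If the residues of the $u_i$ are algebraically dependent over $\bC$, then $(u_1,\dots,u_{s-1})$ vanishes over $K_\nu$ by (S1) and (S3). Otherwise there is no cancellation between monomials of equal valuation, so $\nu(G^2)$ is the least valuation of a monomial of $G^2$. By \eqref{eq:interior} we get $\nu(x_{[s]})>\nu(G^2)$, and so $g$ is a square in $K_\nu$. The sets $A_p$ are distinct and nonempty, so the equation $F=0$ now gives a nontrivial zero of the Pfister form. We conclude by (S2).

Suppose that all $\nu(x_i)=0$. If the residues of the $x_i$ are algebraically dependent, we apply (S1) and (S3) again. Otherwise $\nu(g)=0$. As $\nu$ has no center on $Y$, the least of the numbers $\nu(y_p)$ is negative. Dividing $F=0$ by the corresponding $y_p^2$, we see that $\langle x_{A_1},\dots,x_{A_r}\rangle$ is isotropic over the residue field. We conclude by (S2) and (S3).

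\emph{Step 3.} Let $\overline Y$ be a smooth projective compactification of $Y$ whose boundary is a divisor with smooth components. The $x_i$ are units on $Y$. By Step 2, the class $\alpha$ has no residues on $\overline Y$, and its value at the generic point of each boundary component is zero. By (S4) it defines a homomorphism
\[
\CH_0(\overline Y_K)/2\to H^s(K)
\]
which kills all cycles supported on the boundary. This homomorphism factors through $\CH_0(Y_K)/2$ and takes $\delta_Y$ to $\alpha\ne0$.
\end{proof}

\subsection{The torus directions}
The next statement is a form of the double cone construction \cite{Moe,LS}. The cycle-theoretic argument is due to Lange and Schreieder, and we give it in full in the case we need.

\begin{prop}\label{prop:cone}
Let $B$ be an open subset of a complex affine space of dimension at least two. Let $H$ be a regular function on $B$ whose zero scheme $V$ is a smooth integral hypersurface with $\delta_V\ne0$. Suppose that $B$ and $H$ are defined over an algebraically closed field $\Bbbk\subset\bC$, and let $\tau\in\bC\setminus\Bbbk$. Then
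\[
V'=\{H+u+\tau u^{-1}=0\}\subset B\times\Gm
\]
is smooth and integral, and $\delta_{V'}\ne0$.
\end{prop}

\begin{proof}
The scheme $V'$ is the double cover of $B$ branched along $H^2=4\tau$. This divisor is nonempty and smooth, since $\tau$ is transcendental over $\Bbbk$. Hence $V'$ is smooth and integral.

Assume that $\delta_{V'}=0$. By Lemma \ref{lem:delta}(2) this already holds over a finite extension of $\Bbbk(\tau)$. Embed that extension into $\Bbbk((\pi))$ so that $\tau=\pi^N$ with $N$ even. Regard $V$ as a variety over $\Bbbk$, and put $L=\Bbbk(V)$ and $M=L((\pi))$. By Lemma \ref{lem:delta}(1),
\begin{equation}\label{eq:vanish}
\CH_0(V'_M)/2=0 .
\end{equation}

Consider the model $\{H+u+v=0,\ uv=\pi^N\}\subset B\times\bA^2$ of $V'_M$ over $L[[\pi]]$. Along $u=v=0$ it is smooth over the surface $uv=\pi^N$, because $dH\ne0$ on $V$. Elsewhere it is smooth over $L[[\pi]]$. Pulling back the minimal resolution of the surface, we obtain a regular model $\mathcal V$. Its special fiber is a reduced chain $E_0+\dots+E_N$. Here $E_0\simeq E_N\simeq B_L$. For $0<i<N$ we have $E_i\simeq V_L\times\bP^1$, and $E_i$ meets its neighbors along $V_L\times\{0\}$ and $V_L\times\{\infty\}$. Let $\rho$ denote the projections of these components to $V_L$.

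Let $\mathsf A$ be the Chow group of cycles of relative dimension zero on $\mathcal V$ \cite[\S20.1]{Ful}. It is generated by the curves in the special fiber and the closures of the closed points of $V'_M$. Intersection with Cartier divisors gives a homomorphism
\[
\varphi:\mathsf A\to\CH_0(V_L)/2,\qquad \varphi(\gamma)=\sum_{i=1}^{N-1}i\,\rho_*(E_i\cdot\gamma).
\]

We claim that $\varphi$ kills every curve $\gamma$ contained in a component $E_j$. For $j=0$ and $j=N$ this holds because $\CH_1(B_L)=0$. Let $0<j<N$. The two divisors cut on $E_j$ by its neighbors are linearly equivalent, so their intersections with $\gamma$ have the same image $a\in\CH_0(V_L)$. The special fiber is a principal divisor, so $\rho_*(E_j\cdot\gamma)=-2a$. Since $N$ is even, we find in all cases
\[
\varphi(\gamma)=(j-1)a-2ja+(j+1)a=0 .
\]

By the localization sequence, $\varphi$ factors through $\CH_0(V'_M)/2$. So $\varphi=0$ by \eqref{eq:vanish}. On the other hand, take an $L$-point of $E_1\setminus(E_0\cup E_2)$ above the point of $V(L)$ given by the generic point of $V$. By Hensel's lemma it lifts to a section $\gamma$ of $\mathcal V$, and $\varphi(\gamma)=\delta_V\ne0$. This is a contradiction.
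\end{proof}

\begin{cor}\label{cor:special}
The scheme $X_0$ is smooth and integral of dimension $kc-m$, and $\delta_{X_0}\ne0$.
\end{cor}

\begin{proof}
For $j\ge2$, the equation $F_j=0$ defines a torus with coordinates $u_{j,i}=q_{j,1}\cdots q_{j,i}$, where $1\le i<N_j$. On it we have $q_{j,i+1}\cdots q_{j,N_j}=u_{j,i}^{-1}$. Hence $X_0$ is the hypersurface
\[
F+\sum_{j,i}\bigl(u_{j,i}+\tau_{j,i}u_{j,i}^{-1}\bigr)=0
\]
in the product of $B_0$ and these tori. Start from Proposition \ref{prop:quadric} and apply Proposition \ref{prop:cone} once for each pair $(j,i)$.
\end{proof}

\section{Varieties: the generic fiber}\label{sec:generic}

It remains to put $X_0$ and an open subset of a generic complete intersection into one smooth family.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $w_{ij}$ be the weight of $z_{ij}$. For a minor $\Delta$ of $Z$, let $w(\Delta)$ be the largest weight of its terms, and put
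\[
\Delta^\varepsilon=\varepsilon^{w(\Delta)}\Delta(\varepsilon^{-w_{ij}}z_{ij})\in\bC[\varepsilon][Z].
\]
For $j\in[m]$, let $\mathcal F_j$ be the linear combination, with independent variable coefficients $\lambda$, of all products of $d_j$ polynomials $\Delta^\varepsilon$. Let $S$ be the affine space with coordinates $(\varepsilon,\lambda)$.

For $\varepsilon\ne0$, rescaling the entries identifies $\mathcal F_1=\dots=\mathcal F_m=0$ with the universal complete intersection of degrees $d_1,\dots,d_m$ in the chart of $\Gr_{k,n}$. By Corollary \ref{cor:admissible}, there is a point $o\in S$ with $\varepsilon=0$ at which $\mathcal F_j=F_j$ for all $j$.

Choose an arc $\Spec\,\bC[[\pi]]\to S$ which takes the closed point to $o$ and the generic point to the generic point of $S$. In the pulled back family, let $\mathcal V$ be the open set on which $g\,x_{[s]}\ne0$ and the Jacobian matrix with respect to $Z$ has rank $m$. It is smooth over $\bC[[\pi]]$, and its special fiber is $X_0$ by Corollary \ref{cor:special}. Its geometric generic fiber $U$ is a nonempty open subset of a geometric generic complete intersection $\overline X$, which is smooth and connected. Also $U\ne\overline X$, since $U$ lies in an affine chart.

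By Corollary \ref{cor:special} and Lemma \ref{lem:delta}(3) we have $\delta_U\ne0$. By Lemma \ref{lem:delta}(4), whose proof works over any algebraically closed field, $\overline X$ has no decomposition of the diagonal. Up to extension and isomorphism of algebraically closed ground fields, $\overline X$ is the complete intersection whose coefficients are algebraically independent over $\bQ$. So the same holds for the very general $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $\iota\le0$, then $X$ carries a nonzero holomorphic form of top degree, which excludes a decomposition of the diagonal \cite{BS83}.

Let $\iota\ge1$. Since $c\ge k$, the assumption gives $k(k-1)\le2^{k-1}-2$, and hence $k\ge6$. For $d=2$ we have $\kappa\le c-1$, so case (1) of Theorem \ref{thm:B} applies. For $d\ge3$ we have $k(\kappa+1)\le k(c-1)<2^k$, so case (2) applies.

Finally, a general hyperplane section is irreducible and its equation has degree one in $z_{11}$. Hence it is rational.
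\end{proof}

\begin{example}
A very general quadric section is not stably rational in $\Gr_{6,12}$, in $\Gr_{7,n}$ for $14\le n\le16$, and in $\Gr_{10,n}$ for $20\le n\le62$. A very general quartic section is not stably rational in $\Gr_{2,n}$ for $4\le n\le11$, and in $\Gr_{3,n}$ for $6\le n\le26$.
\end{example}

\begin{example}
Let $n\ge2k$ be arbitrary. If $k\ge6$, then no very general Fano complete intersection of index at most $5$ with $d\ge2$ is stably rational. If $k\ge3$, the same is true for index $1$ and $d\ge3$. The dimension is unbounded in both families, and the frozen variables absorb all but boundedly many entries of $Z$ when $k$ and $d$ are fixed.
\end{example}

\begin{thebibliography}{CTP16}

\bibitem[BS83]{BS83} S.~Bloch, V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).

\bibitem[CT95]{CT95} J.-L.~Colliot-Th\'el\`ene, \emph{Birational invariants, purity and the Gersten conjecture}, Proc. Sympos. Pure Math. 58, Part 1, Amer. Math. Soc., 1995.

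\bibitem[CTP16]{CTP16} J.-L.~Colliot-Th\'el\`ene, A.~Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[EL72]{EL72} R.~Elman, T.~Y.~Lam, \emph{Pfister forms and $K$-theory of fields}, J. Algebra 23 (1972).

\bibitem[FL26]{FL} E.~Feigin, J.-R.~Li, \emph{Specializations of frozen variables for Grassmannian cluster algebra}, arXiv:2611.15611.

\bibitem[Ful98]{Ful} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[LS24]{LS} J.~Lange, S.~Schreieder, \emph{On the rationality problem for low degree hypersurfaces}, preprint, 2024.

\bibitem[LZ25]{LZ} J.~Lange, G.~Zhang, \emph{Torsion order and irrationality of complete intersections}, preprint, 2025.

\bibitem[Mer08]{Mer08} A.~Merkurjev, \emph{Unramified elements in cycle modules}, J. London Math. Soc. 78 (2008).

\bibitem[Moe23]{Moe} S.~W.~Moe, \emph{On stable rationality of polytopes}, preprint, 2023.

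\bibitem[NO22]{NO22} J.~Nicaise, J.~C.~Ottem, \emph{Tropical degenerations and stable rationality}, Duke Math. J. 171 (2022).

\bibitem[Sch19]{Sch19} S.~Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. 32 (2019).

\bibitem[Sc06]{Sc06} J.~Scott, \emph{Grassmannians and cluster algebras}, Proc. London Math. Soc. 92 (2006).

\bibitem[Voi15]{Voi15} C.~Voisin, \emph{Unirational threefolds with no universal codimension 2 cycle}, Invent. Math. 201 (2015).

\bibitem[Yos25]{Yos} T.~Yoshino, \emph{Stable rationality of hypersurfaces in sch\"on affine varieties}, preprint, 2025.

\end{thebibliography}

\end{document}
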